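# Universal covers, isometry groups and generators under the curvature-dimension condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every essentially non-branching CD\*(K,N) space has a simply connected universal cover, answering a question of Mondino and Wei. The proof combines J. Wang's construction of homotopies from arbitrarily small loops with a new counting argument for deck transformations that uses no tangent cones. The same count shows that every essentially non-branching MCP(K,N) space has a Lie isometry group. We also obtain explicit bounds on the number of generators of fundamental groups. For n-manifolds with Ric ≥ 0, we lower the bound for finitely generated subgroups from $n^{n^{20n}}$ to $2n\log_2(32n)$.

## 1. Introduction

Throughout, $(X,d,m)$ is a proper geodesic space with a Radon measure of full support, $K\in\mathbb R$, and $1<N<\infty$. We put
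$$\kappa=\sqrt{\max(-K,0)/N}.$$
The condition CD(K,N) implies the reduced condition CD\*(K,N), so the results apply to both.

### Universal covers

Sormani and Wei [SW] proved that Ricci limit spaces have universal covers, and Mondino and Wei [MW] extended this to RCD\*(K,N) spaces. These covers were shown to be simply connected by Pan and Wei [PW] for non-collapsed limits, and by Wang for all Ricci limits [W1] and all RCD\*(K,N) spaces [W2]. All these proofs use Euclidean tangent cones and consequences of the splitting theorem or the excess estimate. Those tools are unavailable for CD spaces, which include Finsler geometries.

In the remark "Open problems" in the introduction of [MW], Mondino and Wei ask whether an (essentially) non-branching CD\*(K,N) space has a universal cover. To my knowledge this has remained open. Earlier results on fundamental groups of such spaces, as in [BS], assume semi-local simple connectedness.

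**Theorem A.** *Let $X$ be an essentially non-branching CD\*(K,N) space. For every $o\in X$ and $R>0$ there is $r>0$ such that every loop in $B(o,r)$ is contractible in $B(o,R)$. In particular, $X$ has a simply connected universal cover.*

### Isometry groups

The isometry group is known to be a Lie group for Ricci limits [CN] and for RCD\*(K,N) spaces [GS, Sos]. Sosa [Sos] also proved this for essentially non-branching spaces with the measure contraction property MCP(K,N), provided that the tangent cones are almost everywhere Euclidean or similarly well behaved. We remove the hypothesis on tangent cones.

**Theorem B.** *The isometry group of an essentially non-branching MCP(K,N) space is a Lie group.*

Sosa's MCP(2,3) example with non-Lie isometry group shows that essential non-branching cannot be dropped.

### Generators

Under a lower sectional curvature bound and a diameter bound, Gromov [G1] gave an explicit bound, exponential in the dimension, on the number of generators of $\pi_1$. Kapovitch and Wilking [KW] obtained a non-effective bound under a lower Ricci bound; see [SZ] for RCD spaces. For complete $n$-manifolds with Ric ≥ 0, Xu [Xu] made their argument effective: finitely generated subgroups of $\pi_1$ need at most $n^{n^{20n}}$ generators. This is the best explicit bound I know of.

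**Theorem C.** *Let $X$ be an essentially non-branching CD\*(K,N) space.*

1. *If $\operatorname{diam}X\le D$, then $\pi_1(X)$ is generated by at most $2(2\cosh\kappa D)^N-2$ elements.*
2. *If $K=0$, then every finitely generated subgroup of $\pi_1(X)$ is generated by at most $2N\log_2(32N)$ elements. Here $X$ may be non-compact.*

Both bounds are new even for Riemannian manifolds. Flat tori show that the second is optimal up to the logarithmic factor. In large dimensions it also improves Gromov's exponential bound for nonnegative *sectional* curvature. Finite generation has to be assumed in (2), by [BNS].

### Method

The key idea of [W1] is that one need not contract a loop directly. It suffices to deform it, inside a controlled ball, to arbitrarily small loops, and then to iterate. Wang obtains the deformation by controlling the small deck transformations of covers of a ball.

We follow this plan but obtain the control differently. Order the deck transformations by $d(y,gy')$, using *two* base points. If $g$ is not generated by shorter elements, then one half of a geodesic from $y$ to $gy'$ lies in a Dirichlet domain. Measure contraction then bounds the average number of such $g$, uniformly over all covers. This is a two-point variant of Sormani's halfway lemma [Sor]. The count resembles Minkowski's bound $2(2^n-1)$ for the number of facets of a lattice Voronoi cell.

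## 2. Measure contraction on $X$ and its covers

Geodesics are minimizing and have constant speed on $[0,1]$. We write $e_t(\gamma)=\gamma_t$, and $|\gamma|$ for the length. An *optimal plan* is a probability measure $\nu$ on geodesics such that $(e_0,e_1)_*\nu$ is optimal for the cost $d^2$. The space is *essentially non-branching* if every optimal plan between absolutely continuous measures is concentrated on a non-branching set of geodesics.

We use the following case of the definition of CD\*(K,N). Any two compactly supported probability measures $\rho_0m$ and $\rho_1m$ are joined by an optimal plan $\nu$ such that
$$\int\rho_{1/2}^{1-1/N}\,dm\ \ge\ \int\frac{\rho_0(\gamma_0)^{-1/N}+\rho_1(\gamma_1)^{-1/N}}{2\cosh(\kappa|\gamma|/2)}\,d\nu .\tag{1}$$
Here $\rho_{1/2}m$ is the absolutely continuous part of $(e_{1/2})_*\nu$.

Essentially non-branching CD\* spaces satisfy MCP. We use MCP only through the following theorem.

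**Theorem 2.1** (Cavalletti–Mondino [CM, Theorem 1.1]). *Let $X$ be essentially non-branching and MCP(K,N). Let $\mu_0=\rho_0m$ and $\mu_1$ be compactly supported probability measures. There is exactly one optimal plan $\nu$ from $\mu_0$ to $\mu_1$. It is given by a map, that is, $\gamma_0$ determines $\gamma$ almost surely. For $t<1$ we have $(e_t)_*\nu=\rho_tm$, and*
$$\|\rho_t\|_\infty\le(1-t)^{-N}e^{t\Delta\sqrt{(N-1)\max(-K,0)}}\,\|\rho_0\|_\infty ,$$
*where $\Delta=\operatorname{diam}(\operatorname{supp}\mu_0\cup\operatorname{supp}\mu_1)$.*

For a nonempty compact set $C$, a *$C$-segment* is a geodesic $\gamma$ with $\gamma_0\in C$ and $|\gamma|=d(\gamma_1,C)$. We need one observation.

**(O)** *If $\nu$ is a compactly supported probability measure on $C$-segments, then $(e_a,e_b)_*\nu$ is an optimal coupling for all $a,b\in[0,1]$.*

Indeed, $\varphi=d(\cdot,C)$ is 1-Lipschitz and $\varphi(\gamma_t)=t|\gamma|$. So for any coupling of these two marginals, the $L^2$-norm of $d$ is at least
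$$\big|\,\|\varphi\circ e_a\|_{L^2(\nu)}-\|\varphi\circ e_b\|_{L^2(\nu)}\big|=|a-b|\,\big\||\gamma|\big\|_{L^2(\nu)},$$
and $(e_a,e_b)_*\nu$ attains this value.

We also use the standard fact that a continuous surjection of compact metric spaces has a Borel section.

**Lemma 2.2.** *Let $X$ be essentially non-branching and MCP(K,N), and let $C\subset X$ be compact and nonempty.*

(a) *Almost every point is the endpoint of exactly one $C$-segment.*

(b) *Suppose $\operatorname{diam}C\le L$. Every compact family $\mathcal G$ of $C$-segments of length at most $L$ satisfies $m(e_{1/2}\mathcal G)\ge c\,m(e_1\mathcal G)$, where $c=c(K,N,L)>0$.*

*Proof.* If (a) fails, there is a compact set $A$ of positive measure with two Borel selections of $C$-segments ending in $A$ that differ at every point. Push the normalized measure $m|_A$ forward by both selections, average, and reverse time. By (O) the result is an optimal plan. It is not given by a map, contradicting Theorem 2.1.

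For (b), we may assume that $A=e_1\mathcal G$ has positive measure. Use one Borel selection from $\mathcal G$ in the same way. The midpoint measure is concentrated on $e_{1/2}\mathcal G$, and its density is at most $1/(c\,m(A))$ by Theorem 2.1. ∎

Now let $U\subset X$ be open and connected, and let $\pi:Y\to U$ be a connected covering. Give $Y$ the lifted length metric and the lifted measure, again denoted $d$ and $m$. Then $\pi$ is 1-Lipschitz and is locally a measure-preserving isometry. Deck transformations preserve $d$ and $m$.

Suppose that $C\subset Y$ is compact and nonempty, and that
$$\text{the closed $L$-neighbourhood of $\pi(C)$ in $X$ is contained in $U$.}\tag{2}$$
Then the closed $L$-neighbourhood $Z$ of $C$ is compact, and each of its points is the endpoint of a $C$-segment. To see this, project almost minimizing paths to $U$, apply the Arzelà–Ascoli theorem, and lift the limit.

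The next lemma is a local-to-global statement in the spirit of [BS, CS]. We give a proof because $Y$ may be incomplete. When $\kappa=0$, read $\sinh(\kappa a)/\sinh(\kappa b)$ as $a/b$.

**Lemma 2.3.** *Let $X$ be essentially non-branching and CD\*(K,N), and assume (2).*

(a) *Almost every point of $Z$ is the endpoint of exactly one $C$-segment.*

(b) *For every compact family $\mathcal G$ of $C$-segments of length at most $L$, and every rational $t\in(0,1]$,*
$$m(e_t\mathcal G)\ge\Big(\frac{\sinh t\kappa L}{\sinh\kappa L}\Big)^N m(e_1\mathcal G).$$

*Proof.* Let $\nu$ be any probability measure on *reversed* $C$-segments of length at most $L$ with $(e_0)_*\nu\ll m$. Take an integer $M\ge3$ so large that $\pi$ is isometric on every ball $B(z,3L/M)$ with $z\in Z$. Partition $Z$ into finitely many Borel cells of diameter less than $L/M$. Write $z_j(\gamma)=\gamma_{j/M}$.

Suppose that $E$ is a Borel set with $\nu(E)>0$ on which $z_j$ takes values in a single cell. Condition $\nu$ on $E$, restrict the geodesics to a subinterval of $[\frac{j-1}M,\frac{j+1}M]\cap[0,1]$, traversed in either direction, and project to $X$. These arcs lie in one ball on which $\pi$ is isometric. By (O) we obtain an optimal plan in $X$, which we call a *local plan*.

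*Step 1: absolute continuity.* Apply Theorem 2.1 to the local plans on $[\frac{j-1}M,\frac{j+1}M]$. By induction on $j$, the law of $z_j$ has a density $\rho_j$ for $0\le j\le M-1$.

*Step 2: injectivity.* For $0\le j\le M-2$, apply Theorem 2.1 to the local plans on $[\frac jM,\frac{j+1}M]$ in both directions, each time partitioning by the cell of the starting point. This shows that $z_j$ and $z_{j+1}$ determine each other on a set of full measure.

Since this holds for all large $M$, the point $\gamma_0$ determines $\gamma$ almost surely. Part (a) now follows as in Lemma 2.2.

For fixed $M$ it also follows that $z_0,\dots,z_{M-1}$ are each injective on a Borel set of full measure. For Borel subsets $E$ of that set,
$$(z_j)_*(\nu|_E)=\rho_j\,m|_{z_j(E)}.$$

*Step 3: concavity.* Put $f_j=(\rho_j\circ z_j)^{-1/N}$. These functions are integrable because $m(Z)<\infty$. Let $1\le j\le M-2$. By uniqueness of optimal plans, (1) holds for each local plan on $[\frac{j-1}M,\frac{j+1}M]$. Cancelling the common factor $\nu(E)^{1/N-1}$ gives
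$$2\cosh(\kappa L/M)\int_Ef_j\,d\nu\ge\int_E(f_{j-1}+f_{j+1})\,d\nu .$$
As $E$ is arbitrary, $2\cosh(\kappa L/M)f_j\ge f_{j-1}+f_{j+1}$ almost everywhere. The sequence
$$u_j=f_0\,\frac{\sinh(\kappa L(M-1-j)/M)}{\sinh(\kappa L(M-1)/M)}$$
satisfies the corresponding equality, with $u_0=f_0$ and $u_{M-1}=0\le f_{M-1}$. Hence $f_j\ge u_j$. Otherwise the inequality would fail at the first index where $f_j-u_j$ attains its negative minimum.

To prove (b), assume $t<1$ and that $A=e_1\mathcal G$ has positive measure. Define $\nu$ from the normalized measure $m|_A$ by a Borel selection from $\mathcal G$, so that $f_0=m(A)^{1/N}$. Take $tM$ to be a large integer and $j=(1-t)M$. The probability measure $\rho_jm$ is concentrated on $e_t\mathcal G$, and $\rho_j\le u_j^{-N}$. Thus $m(e_t\mathcal G)\ge u_j^N$. Let $M\to\infty$. ∎

## 3. A two-point halfway lemma

Let a group $\Gamma$ act by isometries on a metric space $Y$. Fix $y,y'\in Y$ and put $\ell(g)=d(y,gy')$. Call $g$ *primitive* if it does not belong to the subgroup generated by $\{h:\ell(h)<\ell(g)\}$.

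**Lemma 3.1.** *If $g$ is primitive and $w$ is a midpoint of $y$ and $gy'$, then*
$$d(w,y)=d(w,\Gamma y)\qquad\text{or}\qquad d(w,gy')=d(w,\Gamma y').$$

*Proof.* Otherwise there are $a,b\in\Gamma$ with $d(ay,w)<\ell(g)/2$ and $d(w,by')<\ell(g)/2$. By the triangle inequality through $w$, the three numbers
$$\ell(b)=d(y,by'),\qquad \ell(a^{-1}b)=d(ay,by'),\qquad \ell(a^{-1}g)=d(ay,gy')$$
are less than $\ell(g)$. But $g=b\,(a^{-1}b)^{-1}(a^{-1}g)$, a contradiction. ∎

Now let $X$ be essentially non-branching and CD\*(K,N), and let $\pi:Y\to U$ be a connected regular covering with deck group $\Gamma$. Fix $L>0$. Consider points $x,x'$ whose closed $L$-balls lie in $U$, with lifts $y,y'$.

Let $E(y)$ be the set of endpoints of geodesics $\gamma$ satisfying
$$\gamma_0=y,\qquad|\gamma|\le L,\qquad d(\gamma_{1/2},y)=d(\gamma_{1/2},\Gamma y).$$
These geodesics form a compact family. Put
$$n(x,z)=\#\big(E(y)\cap\pi^{-1}(z)\big),\qquad z\in U.$$
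This does not depend on the lift $y$. It is a Borel function of $(x,z)$, because the conditions on $\gamma$ are closed.

**Proposition 3.2.** *The number of primitive $g$ with $\ell(g)\le L$ is at most $n(x,x')+n(x',x)$. Moreover,*
$$\int_U n(x,z)\,dm(z)\le\big(2\cosh(\kappa L/2)\big)^N\,m\big(\bar B(x,L/2)\big).\tag{3}$$

*Proof.* By Lemma 3.1, each such $g$ satisfies $gy'\in E(y)$ or $g^{-1}y\in E(y')$. The action is free, so the first assertion follows.

The integral in (3) equals $m(E(y))$. By Lemma 2.3(b) with $t=1/2$, it is at most $(2\cosh(\kappa L/2))^Nm(F)$, where
$$F=\{w\in\bar B(y,L/2):d(w,y)=d(w,\Gamma y)\}.$$
For $w\in F$, lifting a geodesic from $\pi(w)$ to $x$ shows that $d(w,y)=d(\pi(w),x)$. So a geodesic from $y$ to $w$ projects to a geodesic in $X$.

Two different points of $F$ over the same point $z$ therefore give two different geodesics from $x$ to $z$. By Lemma 2.2(a), this happens only for a null set of $z$. Hence $m(F)\le m(\bar B(x,L/2))$. ∎

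The right side of (3) does not depend on the cover.

## 4. Proof of Theorem A

Let $\mathbb D$ be a closed round disc and $\alpha:\partial\mathbb D\to X$ a loop. A *$\delta$-filling* of $\alpha$ is a continuous extension of $\alpha$ to $\mathbb D$ minus finitely many open round discs, called holes, such that:

- the holes have disjoint closures in the interior of $\mathbb D$;
- each hole has at most half the radius of $\mathbb D$;
- the boundary of each hole has image of diameter less than $\delta$.

A *lasso* is a loop $\beta\omega\beta^{-1}$, where $\beta$ is a path and $\omega$ is a loop, called its head. If $\alpha$ is freely homotopic in $U$ to a product of lassos whose heads have diameter less than $\delta$, then $\alpha$ has a $\delta$-filling in $U$, with one hole for each lasso.

**Proposition 4.1.** *For every $o\in X$ and $R>0$ there is $r=r(o,R)>0$ such that every loop in $B(o,r)$ has a $\delta$-filling in $B(o,R)$ for every $\delta>0$.*

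*Proof.* Put $U=B(o,R)$, $s=R/10$, $B=B(o,s)$ and $L=4s$.

Let $\Lambda_i$ be the normal subgroup of $\pi_1(U,o)$ generated by lassos whose head lies in an open ball that has radius at most $1/i$ and is contained in $U$. There is a regular covering $(Y_i,o_i)\to(U,o)$ with deck group $\Gamma_i=\pi_1(U,o)/\Lambda_i$ [Sp, §2.5]. These are versions of the $\delta$-covers of [SW]. For $j\ge i$ there are 1-Lipschitz pointed covering maps $Y_j\to Y_i$, equivariant with respect to $\Gamma_j\to\Gamma_i$.

*Step 1: a good pair of points.* Let $n_i$ be the counting function of $Y_i$. By (3), the integrals of $n_i$ over $B\times B$ are bounded independently of $i$. By Fatou's lemma, almost every pair $(x,x')\in B\times B$ satisfies
$$\liminf_{i\to\infty}\big(n_i(x,x')+n_i(x',x)\big)<\infty .\tag{4}$$
By Lemma 2.2(a), we can fix such a pair that is joined by a unique geodesic $\sigma$.

Lift a fixed geodesic from $o$ to $x$, followed by $\sigma$, starting at $o_i$. This gives compatible lifts $y_i,y_i'$ of $x,x'$ with $d(o_i,y_i)<s$ and $d(y_i,y_i')=d(x,x')<2s$.

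*Step 2: a uniform gap.* Put
$$\lambda_i=\min\Big\{L,\ \inf_{g\in\Gamma_i\setminus\{1\}}d(y_i,gy_i')\Big\}.$$
Path lifting shows that $\lambda_i$ is non-increasing. If $\lambda_i<L$, then the infimum is attained by a geodesic whose projection joins $x$ to $x'$ and is different from $\sigma$. Hence $\lambda_i>d(x,x')$ for every $i$.

We claim that $(\lambda_i)$ takes only finitely many values. Suppose $L>\lambda_{i_1}>\dots>\lambda_{i_k}$, and let $j\ge i_k$. For $1\le a\le k$, lift a geodesic realizing $\lambda_{i_a}$ to $Y_j$, starting at $y_j$. It ends at a point $g_ay_j'$, where $g_a$ has nontrivial image in $\Gamma_{i_a}$ and $d(y_j,g_ay_j')=\lambda_{i_a}$.

Every $h\in\Gamma_j$ with $d(y_j,hy_j')<\lambda_{i_a}$ lies in the kernel of $\Gamma_j\to\Gamma_{i_a}$. So $g_1,\dots,g_k$ are distinct primitive elements. By Proposition 3.2,
$$n_j(x,x')+n_j(x',x)\ge k\qquad\text{for all }j\ge i_k.$$
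Thus (4) bounds $k$, which proves the claim.

Consequently there is $\eta\in(0,s)$ with $\lambda_i\ge d(x,x')+\eta$ for all $i$. The triangle inequality gives
$$d(y_i,gy_i)\ge\eta\qquad\text{for all $i$ and all }g\in\Gamma_i\setminus\{1\}.$$

*Step 3: the short deck transformations stabilize.* Let $S_i=\{g\in\Gamma_i:d(o_i,go_i)\le s\}$. The balls $\bar B(gy_i,\eta/3)$, $g\in S_i$, are disjoint, have equal measure, and lie in $\bar B(y_i,L)$. Lemma 2.3(b), with $C=\{y_i\}$ and a rational $t\le\eta/(3L)$, therefore bounds $\#S_i$ independently of $i$.

The maps $S_j\to S_i$ are onto, by lifting geodesics. Hence there is $i_0$ such that $S_i\to S_{i_0}$ is bijective for all $i\ge i_0$.

*Step 4: filling loops.* Let $r=\frac13\min(s,1/i_0)$. Let $\alpha$ be a loop in $B(o,r)$, and let $i\ge i_0$. Divide $\alpha$ into arcs of diameter less than $\min(r,1/i)$, and join the division points to $o$ by geodesics.

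Modulo $\Lambda_i$, each arc can be replaced by a geodesic with the same endpoints. The loop $\alpha$, based at $o$, then becomes a product of geodesic triangles. Each triangle has length less than $3r\le s$, so it defines an element of $S_i$. Each lies in $B(o,2r)$, so this element has trivial image in $S_{i_0}$. By Step 3 it is trivial in $\Gamma_i$.

Thus the class of $\alpha$ lies in $\Lambda_i$ for all $i\ge i_0$. Taking $2/i<\delta$ gives a $\delta$-filling in $U$. ∎

We finish with Wang's iteration [W1, W2], which builds on [PW].

*Proof of Theorem A.* Put $\varepsilon_j=2^{-j-3}R$ for $j\ge0$. The balls $B(x,r(x,\varepsilon_j))$ from Proposition 4.1 cover the compact set $\bar B(o,R)$. So there is $\delta_j>0$ with the following property: every loop of diameter less than $\delta_j$ that meets $\bar B(o,R)$ has, for every $\delta>0$, a $\delta$-filling whose image has diameter at most $2\varepsilon_j$.

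Let $\alpha$ be a loop in $B(o,\min(R/4,\delta_0/3))$. Regard $\mathbb D$ as the hole of generation $0$. Inductively, extend the map into each hole of generation $j$ by a $\delta_{j+1}$-filling whose image has diameter at most $2\varepsilon_j$. The new holes form generation $j+1$. Since $\sum_j2\varepsilon_j=R/2$, all images stay in $\bar B(o,3R/4)$, so the induction continues.

The values assigned in a closed hole of generation $j$ lie within $\sum_{i\ge j}2\varepsilon_i=2^{-j-1}R$ of any one of its boundary values. At a point that lies in a hole of every generation, define the map as the limit of these boundary values. This gives a map $\Phi:\mathbb D\to\bar B(o,3R/4)$ extending $\alpha$.

For each $j$, the disc is a finite union of closed sets: the closed holes of generation $j$, and the complement of their interiors. On that complement $\Phi$ is continuous. On each closed hole its image has diameter at most $2^{-j}R$. So the oscillation of $\Phi$ at any point is at most $2^{1-j}R$ for every $j$. Hence $\Phi$ is continuous, and it contracts $\alpha$ in $B(o,R)$.

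Finally, $X$ is connected, locally path connected and semi-locally simply connected, so it has a simply connected universal cover. ∎

## 5. Proof of Theorem B

The isometry group of a proper metric space is locally compact. By Dikranjan and Shakhmatov [DS], *a locally compact group with no infinite compact metrizable zero-dimensional subgroup is a Lie group.*

So let $H$ be a compact metrizable zero-dimensional group of isometries of $X$. We show that $H$ is finite. Choose open normal subgroups $H_1\supset H_2\supset\cdots$ that form a neighbourhood base at the identity.

*Step 1: an invariant measure.* Let $\bar m=\int_Hh_*m\,dh$, using normalized Haar measure (compare [SR]). This is an $H$-invariant Radon measure of full support. Lemma 2.2 holds for each $h_*m$ with the same constant, and its conclusions are preserved by averaging. So Lemma 2.2 holds for $\bar m$. In this section, "almost every" refers to $\bar m$.

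Let $k_j(z)=[H:H_j\operatorname{Stab}(z)]$ be the number of $H_j$-orbits in $Hz$. Let $k_j$ be its maximum over $X$, attained at a point $z_j$. Almost every $z$ has a unique nearest point in $Hz_j$, and $\operatorname{Stab}(z)$ must fix that point. Hence $k_j(z)=k_j$ almost everywhere. This is the principal orbit argument of [GKMS].

*Step 2: counting.* Let $\Omega$ be a compact $H$-invariant set with nonempty interior, and fix $L>\operatorname{diam}\Omega$. Let $\Omega'$ be the closed $L$-neighbourhood of $\Omega$. For $y\in\Omega$ put
$$F_j(y)=\{w\in\Omega':d(w,H_jy)=d(w,Hy)\}.$$
Each of the $k_j(y)$ orbits of $H_j$ in $Hy$ gives an $H$-translate of this set. These translates cover $\Omega'$, and by Lemma 2.2(a) with $C=Hy$ they overlap in null sets. Hence $\bar m(F_j(y))=\bar m(\Omega')/k_j(y)$.

Let $E_j(y)\subset\Omega$ be the set of endpoints in $\Omega$ of $H_jy$-segments whose midpoint lies in $F_j(y)$. It is compact and $H_j$-invariant. Let $n_j(y,y')$ be the number of $H_j$-orbits in $Hy'\cap E_j(y)$. This Borel function depends only on the orbits $Hy$ and $Hy'$. By invariance of $\bar m$ and Lemma 2.2(b),
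$$\int_\Omega\frac{n_j(y,y')}{k_j(y')}\,d\bar m(y')=\bar m(E_j(y))\le\frac{\bar m(\Omega')}{c\,k_j(y)} .$$

By Step 1, the integrals of $n_j$ over $\Omega\times\Omega$ are therefore uniformly bounded. Using Fatou's lemma and Lemma 2.2(a), choose $y,y'\in\Omega$ such that:

- $\liminf_j\big(n_j(y,y')+n_j(y',y)\big)<\infty$;
- $k_j(y')=k_j$ for all $j$;
- $y$ has a unique nearest point in $Hy'$.

Moving $y'$ within its orbit, we may assume that this nearest point is $y'$.

*Step 3: the orbit $Hy'$ is finite.* Suppose not. Then $y'$ is not isolated in the compact homogeneous space $Hy'$. For large $j$ the set $Hy'\setminus H_jy'$ is compact and nonempty. Let $g_jy'$ be a point of this set nearest to $y$, and put $\lambda_j=d(y,g_jy')$.

Uniqueness of the nearest point gives $\lambda_j>d(y,y')$. Since $\bigcap_jH_jy'=\{y'\}$ and $y'$ is not isolated, $\lambda_j\to d(y,y')$. So $(\lambda_j)$ takes infinitely many values.

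Every $h$ with $d(y,hy')<\lambda_j$ belongs to the subgroup $H_j\operatorname{Stab}(y')$, and $g_j$ does not. Thus $g_j$ is primitive. For $J\ge j$, normality of $H_J$ and the choice of $g_j$ give
$$d(H_Jy,g_jy')=d(H_Jy',g_j^{-1}y)=d(y,H_Jg_jy')=\lambda_j .\tag{5}$$
So a geodesic from $y$ to $g_jy'$ is an $H_Jy$-segment. Its reverse, translated by $g_j^{-1}$, is an $H_Jy'$-segment. Lemma 3.1 now gives
$$g_jy'\in E_J(y)\qquad\text{or}\qquad g_j^{-1}y\in E_J(y').$$
By (5), different values of $\lambda_j$ give different $H_J$-orbits. Hence $n_J(y,y')+n_J(y',y)\to\infty$, a contradiction.

*Step 4: conclusion.* We now have $k_j(z)\le k_j\le\#Hy'$ for all $z$ and $j$. Thus every orbit is finite, and every point is fixed by some $H_j$. So some $H_j$ fixes a set of positive measure pointwise.

As observed in [Sos], the fixed set of an isometry $h\ne1$ is null. Indeed, if $hz\ne z$, then each fixed point of $h$ is the endpoint of two $\{z,hz\}$-segments, and Lemma 2.2(a) applies. Therefore this $H_j$ is trivial, and $H$ is finite. ∎

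## 6. Proof of Theorem C

By Theorem A, $\pi_1(X)$ is the deck group of the universal cover $\widetilde X$. In this section $U=X$, so (2) always holds.

### Part (1)

Apply Section 3 to $\widetilde X$ with $L=2D$. By (3), there is a pair $x,x'$ with
$$n(x,x')+n(x',x)\le2(2\cosh\kappa D)^N .$$
Choose lifts with $d(y,y')=d(x,x')$. The sublevel sets of $\ell$ are finite, so induction on $\ell$ shows that the primitive elements generate $\pi_1(X)$.

Every point of $\widetilde X$ is within $D$ of every orbit. By Lemma 3.1, each primitive element therefore has $\ell(g)\le2D$, and is counted in Proposition 3.2. The identity is not primitive, but it contributes to both counts, since $y'\in E(y)$ and $y\in E(y')$. So there are at most $2(2\cosh\kappa D)^N-2$ primitive elements. ∎

### Part (2)

For the sharper bound we cut geodesics into many pieces instead of two.

**Proposition 6.1.** *Let $K=0$, and let $Y\to X$ be a connected covering. If its deck group contains a subgroup $H\cong(\mathbb Z/p)^k$, with $p$ prime and $k\ge1$, then*
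$$p^k\le2\big(8k(p-1)\big)^N .$$
*Consequently $k\le2N\log_2(16N)$.*

*Proof.* Write $m^2=m\otimes m$. For a compact family $\mathcal G$ of geodesics in $Y$ and rational $0\le s<t\le1$, we have
$$m^2\big((e_s,e_t)\mathcal G\big)\ge(t-s)^N\,m^2\big((e_0,e_1)\mathcal G\big).\tag{6}$$
This follows by applying Lemma 2.3(b) and Fubini's theorem twice. First contract towards $\gamma_0$ with ratio $t$, and then contract towards $\gamma_t$ with ratio $(t-s)/t$.

Put $q=2k(p-1)$. Given a geodesic $\gamma$, let $z_j=\gamma_{j/q}$. Call $j\in\{1,\dots,q\}$ *good* if $d(z_{j-1},z_j)=d(z_{j-1},Hz_j)$. We claim that at least $q/2$ indices are good.

For each bad $j$, choose $a_j\in H$ with $d(z_{j-1},a_jz_j)<d(z_{j-1},z_j)$. Olson's theorem [Ol] says that *any sequence of more than $k(p-1)$ elements of $(\mathbb Z/p)^k$ has a nonempty subsequence with trivial product.* If the claim fails, there is thus a nonempty set $S$ of bad indices with $\prod_{j\in S}a_j=1$. Put $b_j=\prod_{i\in S,\,i\le j}a_i$. Then $b_0=b_q=1$, and
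$$d(z_0,z_q)\le\sum_jd(b_{j-1}z_{j-1},b_jz_j)<\sum_jd(z_{j-1},z_j)=d(z_0,z_q).$$
This contradiction proves the claim.

Fix $o\in Y$ and let $a=\operatorname{diam}Ho$. Let $\Omega$ and $\Omega'$ be the closed neighbourhoods of $Ho$ of radii $R$ and $2R+a$. Geodesics with endpoints in $\Omega$ stay in $\Omega'$. By Lemma 2.3(b),
$$m(\Omega')\le m\big(\bar B(o,2R+2a)\big)\le(2+2a/R)^N\,m(\Omega).$$

Let $P=\{(u,v)\in\Omega'\times\Omega':d(u,v)=d(Hu,v)\}$. For fixed $u\in\Omega'$, the $H$-translates of the slice $\{v:(u,v)\in P\}$ cover $\Omega'$. They overlap in null sets, by freeness of the action and Lemma 2.3(a). Hence $m^2(P)=p^{-k}m(\Omega')^2$.

Let $\mathcal G_j$ be the compact family of geodesics with endpoints in $\Omega$ for which $j$ is good. The claim and (6) give
$$\frac q2\,m(\Omega)^2\le\sum_{j=1}^qm^2\big((e_0,e_1)\mathcal G_j\big)\le q\cdot q^N\,p^{-k}\,m(\Omega')^2 .$$
Letting $R\to\infty$ yields $p^k\le2(4q)^N$, which is the first assertion.

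For the second, put $u=k/N$. If $u<8$, there is nothing to prove. If $u\ge8$, then $2^{k-N}\le p^{k-N}\le2(8k)^N$, so
$$u\le1+\log_2(16N)+\log_2u\le\log_2(16N)+u/2 .$$
Thus $u\le2\log_2(16N)$. ∎

Now let $\Gamma\le\pi_1(X)$ be finitely generated. By Lemma 2.3(b), balls about a point of $\widetilde X$ have measure $O(R^N)$. Packing disjoint translates of a small ball shows that $\Gamma$ has polynomial growth of degree at most $N$.

By Gromov's theorem [G2], $\Gamma$ is virtually nilpotent. It therefore has a normal, torsion-free, nilpotent subgroup $\Gamma_0$ of finite index. The Hirsch length of $\Gamma_0$ is at most its growth degree [Ba], so $\Gamma_0$ is generated by at most $N$ elements.

Suppose that a Sylow $p$-subgroup of $\Gamma/\Gamma_0$ needs exactly $k\ge1$ generators. Its Frattini quotient is $(\mathbb Z/p)^k$. So there are subgroups $\Lambda'\lhd\Lambda\le\Gamma$ with $\Lambda/\Lambda'\cong(\mathbb Z/p)^k$. This quotient is a group of deck transformations of $\widetilde X/\Lambda'\to X$. Proposition 6.1 gives $k\le2N\log_2(16N)$.

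Guralnick [Gu] and Lucchini [Lu] proved, using the classification of finite simple groups, that *a finite group whose Sylow subgroups are all generated by $k$ elements is generated by $k+1$ elements.* Hence $\Gamma$ is generated by at most
$$N+1+2N\log_2(16N)\le2N\log_2(32N)$$
elements. ∎
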